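\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\M}{\mathbf{M}_\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\seg}[1]{[\![#1]\!]}

\begin{document}

\title[Vortex junctions]{Vortex junctions and straight ends for minimizers of the type-I Ginzburg--Landau energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every type-I coupling $0<\lambda<1$, we show that entire minimizers of the magnetic Ginzburg--Landau energy in $\R^3$ with linear energy growth need not be two-dimensional. There is a minimizer in which two simple vortex lines merge into a double one, and there are infinitely many inequivalent minimizers with three ends. These are static versions of the string junctions predicted in the physics literature. We also prove that every minimizer of linear growth has finitely many ends, and that each end is exponentially localized around a fixed half-line. No symmetry is imposed, and neither uniqueness nor nondegeneracy of planar vortices is assumed. The proof combines energy bounds that match up to a constant with conservation laws, following Geng's treatment of Allen--Cahn triple junctions.
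\end{abstract}

\keywords{Ginzburg--Landau equations, abelian Higgs model, vortex junction, entire minimizer, De Giorgi conjecture}

\maketitle

\section{Introduction}

This paper is about entire solutions $\Phi=(u,A)$ in $\R^3$ of the magnetic Ginzburg--Landau, or abelian Higgs, equations
\begin{equation}\label{GL}
D^*Du=\tfrac\lambda2(1-|u|^2)u,\qquad d^*F=\langle iu,Du\rangle .
\end{equation}
Here $u$ is a complex function, $A$ is a real $1$-form, $D=d-iA$, $F=dA$, and $\langle a,b\rangle=\operatorname{Re}(\bar ab)$. We call $\Phi$ an \emph{entire minimizer} if no compactly supported perturbation lowers the energy
\[
E(\Phi,\Omega)=\int_\Omega e(\Phi),\qquad e(\Phi)=\frac12|Du|^2+\frac12|F|^2+\frac\lambda8(1-|u|^2)^2 .
\]
Such a pair is smooth in a suitable gauge and satisfies $|u|\le1$. We work under two assumptions.
\begin{enumerate}
\item[(H1).] The coupling is of type I, that is, $0<\lambda<1$.
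\item[(H2).] $\liminf_{R\to\infty}R^{-1}E(\Phi,B_R)<\infty$.
\end{enumerate}

A pair is \emph{vacuum} on an open set if $e(\Phi)=0$ there. The \emph{tension} of degree $d\in\mathbb Z$ is
\[
\sigma_d=\inf\Big\{E(\Phi,\R^2):\ \Phi\text{ is vacuum outside a compact set},\ \int_{\R^2}F=2\pi d\Big\}.
\]
A \emph{planar minimizer} of degree $d$ is a solution on $\R^2$ with winding number $d$ at infinity and energy $\sigma_d$. Its pull-back under the orthogonal projection of $\R^3$ onto a plane $\xi^\perp$, oriented by the unit vector $\xi$, is a \emph{straight vortex}. The \emph{axis} of this vortex is the line parallel to $\xi$ through the barycenter of the planar energy density. Straight vortices are entire minimizers satisfying (H2). The De Giorgi type question for \eqref{GL} is whether there are any others, apart from the vacuum.

Our first theorem describes all minimizers at infinity.

\begin{theorem}\label{thm:ends}
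Assume (H1), and let $\Phi$ be an entire minimizer that satisfies (H2) and is not vacuum. Then there are $m\ge2$ nonzero integers $d_i$ and half-lines $\Gamma_i=\{b_i+t\xi_i:t\ge0\}$, with distinct unit directions $\xi_i$, such that:
\begin{enumerate}
\item $E(\Phi,B_R)-R\sum_i\sigma_{d_i}$ has a finite limit as $R\to\infty$.
\item $e(\Phi)(x)\le C\exp\big(-c\dist(x,\bigcup_i\Gamma_i)\big)$ for some $C,c>0$.
\item Every sequence $t_k\to\infty$ has a subsequence along which $\Phi(\cdot+b_i+t_k\xi_i)$ converges in $C^\infty_{loc}$, modulo gauge, to a straight vortex of degree $d_i$ with axis $\R\xi_i$.
\item Flux, force and torque are balanced:
\begin{equation}\label{balance}
\sum_id_i=0,\qquad\sum_i\sigma_{d_i}\xi_i=0,\qquad\sum_i\sigma_{d_i}b_i\times\xi_i=0 .
\end{equation}
\end{enumerate}
\end{theorem}

We call the $\Gamma_i$ the \emph{ends} of $\Phi$. Our second theorem answers the question above. A \emph{cheapest splitting} of an integer $n\ge1$ is a decomposition $n=p+q$ into nonzero integers for which $\sigma_p+\sigma_q$ is least. One always exists, because $\sigma_d\to\infty$ as $|d|\to\infty$.

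\begin{theorem}\label{thm:junction}
Assume (H1). For every $n\ge1$ and every cheapest splitting $n=p+q$, there is an entire minimizer satisfying (H2) with exactly three ends. The ends have degrees $p,q,-n$, and they can be taken to issue from the origin.

The splitting $2=1+1$ is always cheapest. In the corresponding minimizer the two simple ends meet at the angle $2\arccos(\sigma_2/2\sigma_1)$.
\end{theorem}

\begin{rmk}
Theorem \ref{thm:junction} gives infinitely many inequivalent minimizers that are not two-dimensional. At $\lambda=1$ one has $\sigma_d=\pi|d|$, so the angle above is zero and the junction degenerates. We make no claim about $\lambda>1$.
\end{rmk}

\begin{rmk}
In Theorem \ref{thm:ends}(3) the degree and the axis of the limit do not depend on the sequence. We do not prove the same for its cross-section. That follows whenever the planar minimizer of degree $d_i$ is unique modulo gauge and translations, a property we never use.
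\end{rmk}

For the scalar Allen--Cahn equation, Savin \cite{Savin} proved that entire minimizers are one-dimensional up to dimension seven. For the Ginzburg--Landau energy without magnetic field, Sandier and Shafrir \cite{SSh} conjectured that the straight vortex is the only nonconstant minimizer in $\R^3$. With magnetic field, most of the higher-dimensional theory concerns the self-dual coupling $\lambda=1$. There the energy converges to area in codimension two \cite{PS,PPS}. De Philippis, Halavati and Pigati \cite{DHP} showed that self-dual minimizers whose density at infinity is close to that of one vortex are two-dimensional; see also \cite{NW}. Solutions that are not two-dimensional have been constructed in $\R^4$ \cite{LMWW,BdP}.

When $\lambda<1$, vortices attract \cite{JR} and symmetric vortices of every degree are stable \cite{GS}. Bettencourt and Kibble \cite{BK} predicted that type-I strings can therefore join in Y-shaped junctions, and such junctions appear in simulations \cite{BLM,Salmi}. To our knowledge, no solution of \eqref{GL} of this kind had been proved to exist, minimizing or not. Nor do we know an earlier description of the ends of three-dimensional minimizers for $\lambda<1$.

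Our model is the theory of triple junctions for the planar Allen--Cahn system. Minimizing junctions without symmetry were constructed by Alikakos and Geng \cite{AG} and by Sandier and Sternberg \cite{SSt}. Geng \cite{Geng} then proved that their interfaces converge to fixed half-lines; see also \cite{Geng2}. The central idea of this paper is taken from \cite{Geng}. A lower bound on circles matches a conical competitor up to a constant, so the radial derivative has finite energy. The Hamiltonian identities of Schatzman \cite{Sch} and Gui \cite{Gui} then prevent the interfaces from drifting.

The proof runs as follows. Attraction makes the tensions strictly subadditive. Comparing $\Phi$ with a star of straight tubes, and using that sums of tensions form a discrete set, we show that $E(\Phi,B_R)/R$ has a limit $\Theta$. This takes the place of the monotonicity formula of the self-dual case. On a sphere whose energy is close to $\Theta$, the vortices form clusters of bounded size that are far apart. It follows that
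\[
E(\Phi,B_R)=\Theta R+O(1)
\]
and that the radial part of the energy is finite. The force carried by an end then fixes its direction, and the torque fixes its axis. Force and torque are used similarly for surfaces of constant mean curvature \cite{KKS}; here they replace the nondegeneracy hypothesis of \cite{Geng}. To construct a junction, we show that the star of a cheapest splitting is the unique optimal network for its endpoints. We then follow its vertex from the scale of a large ball down to unit scale.

Section \ref{sec:prelim} collects local estimates and properties of the tensions. Theorem \ref{thm:ends} is proved in Section \ref{sec:ends} and Theorem \ref{thm:junction} in Section \ref{sec:junction}.

\section{Preliminaries}\label{sec:prelim}

From now on (H1) is in force. We write $S_r=\partial B_r$, oriented by the outer normal $\nu$, and $\mathbb D_t(x)$ for a geodesic disc in a sphere or plane. The constants $c,C>0$ may change from line to line.

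A \emph{configuration} is a section $u$ of a Hermitian line bundle, with $|u|\le1$, together with a unitary connection, such that locally $u\in H^1$ and $A,F\in L^2$. Truncation of $|u|$ does not increase the energy, and compactly supported perturbations in this class can be mollified. So this choice of class does not affect minimality. A \emph{slice} is the pull-back of a configuration to a surface. Configurations on adjacent domains can be glued if their slices on the common boundary are gauge equivalent. Line bundles over a ball are trivial and gauge transformations on a sphere extend to the ball, so competitors may be assembled from pieces given in different gauges.

Put $\rho=|u|$ and $Z=Z(\Phi)=\{\rho\le\frac12\}$. Where $u=\rho\exp(i\varphi)\ne0$, the form $Q=d\varphi-A$ is gauge invariant, and
\[
e=\tfrac12|d\rho|^2+\tfrac12\rho^2|Q|^2+\tfrac12|dQ|^2+W(\rho),\qquad W(\rho)=\tfrac\lambda8(1-\rho^2)^2 .
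\]
There \eqref{GL} reads
\begin{equation}\label{polar}
-\Delta(1-\rho)+\tfrac\lambda2\rho(1+\rho)(1-\rho)=\rho|Q|^2,\qquad d^*dQ+\rho^2Q=0 .
\end{equation}
If $u\ne0$ on the boundary of a disc $\mathbb D$, the \emph{degree} in $\mathbb D$ is the winding number of $u$ in a trivialization over $\mathbb D$. The vorticity $J=d(A+\langle iu,Du\rangle)$ satisfies
\begin{equation}\label{J}
|J|\le(1-\rho^2)|F|+|Du|^2\le\frac{2}{\sqrt\lambda}\,e,\qquad
\int_{\mathbb D}J=2\pi\deg-\int_{\partial\mathbb D}(1-\rho^2)Q .
\end{equation}
The \emph{product} of two configurations is $(u_1u_2,A_1+A_2)$. Under products, degrees add and $\sqrt e$ is subadditive. Using conjugation, products of distant translates, and \eqref{J}, we get
\begin{equation}\label{sigma}
\sigma_0=0,\qquad\sigma_{-d}=\sigma_d,\qquad\sigma_{p+q}\le\sigma_p+\sigma_q,\qquad\sigma_d\ge\pi\sqrt\lambda\,|d| .
\end{equation}
In particular, the set $\Sigma$ of finite sums of tensions meets each bounded interval in a finite set.

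A smooth configuration is \emph{tame} if $|D^ku|+|\nabla^{k-1}F|\le C_k$ for all $k\ge1$. For a family, the constants are understood to be uniform. A tame sequence subconverges in $C^\infty_{loc}$ modulo gauge. Solutions whose energy on unit balls is bounded are tame, by elliptic estimates in local Coulomb gauges.

\begin{lemma}\label{lem:reg}
(1) If $\Phi$ solves \eqref{GL} in $B_s(x)\subset\R^3$, with $s\ge2$ and $E(\Phi,B_s(x))\le s^3$, then the tame bounds hold at $x$ with constants depending only on $\lambda$.

(2) A tame solution on $\R^2$ or $\R^3$ satisfies
\[
e(x)\le C\exp(-c\dist(x,Z)),\qquad e(x)+|\nabla e(x)|\le CE(\Phi,B_1(x)).
\]
\end{lemma}

\begin{proof}
(1) We use a maximum principle argument that goes back to \cite{JT}. For $w=\frac12(1-\rho^2)$, the equations and Kato's inequality give
\begin{equation}\label{w}
\Delta w=\lambda\rho^2w-|Du|^2,\qquad\Delta|F|\ge\rho^2|F|-|Du|^2 .
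\end{equation}
Since $\lambda<1$, the function $(|F|-w)_+$ is subharmonic. The mean value inequality bounds $|F|$ on $B_1(x)$, and elliptic estimates in Coulomb gauge give the rest.

(2) Let $\zeta\ge0$ have compact support disjoint from $Z$. Testing the second equation of \eqref{polar} with $\zeta^2Q$ gives
\begin{equation}\label{agmon}
\int\zeta^2(|dQ|^2+\rho^2|Q|^2)\le2\int\zeta|d\zeta||Q||dQ| .
\end{equation}
For $2\le s<\dist(x,Z)$, take $\zeta(y)=(\exp(-|y-x|/4)-\exp(-s/4))_+$. We get $\int_{B_1(x)}|Q|^2\le C\exp(-cs)$. By tameness and interpolation, $Q$ and $dQ$ decay pointwise. The maximum principle in the first equation of \eqref{polar} gives the decay of $1-\rho$, and interpolation gives that of $d\rho$.

The second estimate follows from tameness unless $E(\Phi,B_1(x))$ is small. In that case $\rho\ge\frac12$ on $B_{1/2}(x)$. There \eqref{polar} and its consequence $d^*(\rho^2Q)=0$ can be read as a homogeneous linear elliptic system for $(1-\rho,Q)$ with uniformly smooth coefficients. So the derivatives of $(1-\rho,Q)$ at $x$ are bounded by $CE(\Phi,B_1(x))^{1/2}$.
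\end{proof}

\begin{lemma}\label{lem:cut}
Let $\Phi$ be a configuration on a planar disc $\mathbb D_t$, $t\ge1$, with $\rho\ge\frac12$ on the boundary and degree $d$. Then
\[
E(\Phi,\mathbb D_t)\ge\sigma_d-C\int_{\partial\mathbb D_t}e .
\]
\end{lemma}

\begin{proof}
On $t<|x|<t+1$, pull back the boundary slice along rays, keep its phase, and multiply $1-\rho$ and $Q$ by $t+1-|x|$. Continue by the vacuum. The added energy is at most $C\int_{\partial\mathbb D_t}e$.
\end{proof}

Consequently, a planar configuration of finite energy with $\rho\to1$ and winding number $d$ at infinity has energy at least $\sigma_d$. If equality holds, it is a planar minimizer.

\begin{lemma}\label{lem:dec}
Let $\Phi_k$ be tame configurations of bounded energy on spheres $S_{r_k}$, with $r_k\to\infty$. Along a subsequence there are $L>0$ and finitely many points $y_{k,a}\in Z(\Phi_k)$, whose mutual distances tend to infinity, with the following properties.
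\begin{enumerate}
\item $Z(\Phi_k)\subset\bigcup_a\mathbb D_L(y_{k,a})$, and the degree $n_a$ in $\mathbb D_L(y_{k,a})$ is independent of $k$.
\item Recentered at $y_{k,a}$, the $\Phi_k$ converge modulo gauge to a planar configuration $\Psi_a$ of degree $n_a$ and positive energy.
\item The points $y_{k,a}/r_k$ converge. If $\xi_i$ are the distinct limits and $d_i$ is the sum of the $n_a$ belonging to $\xi_i$, then
\begin{equation}\label{chain}
\sum_i\sigma_{d_i}\le\sum_a\sigma_{n_a}\le\sum_aE(\Psi_a,\R^2)\le\lim_kE(\Phi_k,S_{r_k}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
A unit disc centered at a point of $Z(\Phi_k)$ carries energy at least $c$. So $Z(\Phi_k)$ is covered by boundedly many discs of radius $2$. Group together those that stay at bounded distance along a subsequence, and use tameness to get (1) and (2). Each $\Psi_a$ is tame and has finite energy, so its modulus tends to $1$ at infinity. Now \eqref{chain} follows from \eqref{sigma}, Lemma \ref{lem:cut} and Fatou's lemma.
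\end{proof}

We call $(\xi_i,d_i)$ the \emph{limit data} of the subsequence. The next proposition makes the attraction of type-I vortices precise. We include a proof because we need it without symmetry.

\begin{proposition}\label{prop:sigma}
A planar minimizer exists in every degree. Moreover, for nonzero integers $p,q,d$,
\begin{equation}\label{strict}
\sigma_{p+q}<\sigma_p+\sigma_q,\qquad\sigma_1\le\sigma_d .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the strict inequality, when minimizers $\Phi_1,\Phi_2$ of degrees $p,q$ exist.} Fix $\sqrt\lambda<\beta<\alpha<1$. Apply \eqref{agmon} to truncations of $\exp(\alpha|x|)$, cut off on a disc outside which $\rho_j\ge(1+\alpha)/2$. This gives
\[
\int\exp(2\alpha|x|)\big(\rho_j^2|Q_j|^2+|F_j|^2\big)<\infty,\qquad j=1,2.
\]
By \eqref{w}, $-\Delta w_j+\lambda w_j\ge0$, so $w_j>0$. Since $\exp(-\beta|x|)$ is a subsolution for large $|x|$, we have $w_j\ge c\exp(-\beta|x|)$.

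Translate $\Phi_2$ by a large distance $L$, and put
\[
\Phi=\Big(\frac{u_1u_2}{\max(\rho_1,\rho_2)},\ A_1+A_2\Big).
\]
This configuration has degree $p+q$ and modulus $\min(\rho_1,\rho_2)$. Hence almost everywhere
\[
e(\Phi)\le e(\Phi_1)+e(\Phi_2)-W(\max(\rho_1,\rho_2))+\rho_1|Q_1|\,\rho_2|Q_2|+|F_1||F_2| .
\]
The last two terms have integral at most $C\exp(-\alpha L)$. On the unit disc about the midpoint, $W(\max(\rho_1,\rho_2))\ge c\exp(-\beta L)$. So $E(\Phi,\R^2)<\sigma_p+\sigma_q$ for large $L$.

\emph{Step 2: existence.} Minimize the energy on the bundle of degree $d\neq0$ over $S_k$. Transplanting planar competitors shows that the minimum is at most $\sigma_d+o(1)$. The minimizers are tame, so Lemma \ref{lem:dec} gives $\sum n_a=d$ and $\sum E(\Psi_a,\R^2)\le\sigma_d$. By subadditivity each $\Psi_a$ is a planar minimizer, and $n_a\ne0$ because its energy is positive. By Step 1 there is only one of them.

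\emph{Step 3: $\sigma_1\le\sigma_d$.} We use the max-flow min-cut principle. By mollification and Sard's theorem, it suffices to consider a smooth $\Phi$ of degree $d$ that is vacuum outside a disc and has only nondegenerate zeros. Then $Q\in L^1$ and $dQ+F=2\pi\sum_an_a\delta_a$, summed over the zeros $a$. For a bounded set $U$ of finite perimeter with no zero on its boundary, put
\[
K(U)=\int_{\partial^*U}|Q|+\int_U|F| .
\]
If $K(U)<2\pi$, the zeros in $U$ have total degree $0$, by Stokes' theorem. Also
\[
K(U\setminus U')+K(U'\setminus U)\le K(U)+K(U').
\]
Suppose that every zero lies in a set with $K<2\pi$. For each pair of these sets in turn, we can replace one by its difference with the other, keeping $K<2\pi$ and the same union. We end with disjoint sets that cover the zeros, so $d=0$, a contradiction.

Hence there is a zero $a$ such that $K(U)\ge2\pi$ whenever $a\in U$. The coarea formula gives
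\[
2\pi|h(a)|\le\int|Q||dh|+|F||h|\qquad\text{for all }h\in C_c^\infty(\R^2).
\]
By the Hahn--Banach theorem there are $Q',F'$ with $|Q'|\le|Q|$, $|F'|\le|F|$ and $dQ'+F'=2\pi\delta_a$. Choose $A'\in H^1_{loc}$ with $dA'=F'$. Then $Q'+A'=d\theta_a+d\chi$, where $\theta_a$ is the polar angle at $a$ and $\chi\in W^{1,1}_{loc}$. The configuration $(\rho\exp(i\theta_a+i\chi),A')$ is vacuum outside a disc, has flux $2\pi$, and has energy at most $E(\Phi,\R^2)$.
\end{proof}

The strict inequality has the following immediate consequence.

\begin{corol}\label{cor:eq}
If equality holds throughout \eqref{chain}, then each $\xi_i$ comes from exactly one index $a$, each $d_i$ is nonzero, and each $\Psi_a$ is a planar minimizer.
\end{corol}

\section{Proof of Theorem \ref{thm:ends}}\label{sec:ends}

\subsection{Comparison with a star of vortex lines}

\begin{lemma}\label{lem:glue}
Let $\Phi_0,\Phi_1$ be tame configurations on the trivial bundle over a large sphere $S_r$, with energy at most $M$. Suppose that $Z(\Phi_0)\cup Z(\Phi_1)$ lies in at most $M$ discs with radii in $[1,M]$ and disjoint doubles, and that the two degrees agree in each disc. Then there is a configuration on $B_r\setminus B_{r-1}$ of energy at most $C$ whose boundary slices are $\Phi_0$ and a dilate of $\Phi_1$, up to gauge. The constant is independent of $r$. If there are no discs, the energy is at most $C(E(\Phi_0,S_r)+E(\Phi_1,S_r))$.
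\end{lemma}

\begin{proof}
Outside the discs, $u_1\bar u_0$ has a single-valued argument. After a gauge change the phases of $u_0$ and $u_1$ agree there, so that $A_1-A_0=Q_0-Q_1$.

On the double of a disc $\mathbb D$, write $A_1-A_0=\alpha+d\chi$ with $\alpha$ bounded; this is possible because $F_1-F_0$ is bounded. Then $d\chi$ is bounded on the annulus, so $\chi$ extends from the annulus to a function $\tilde\chi$ with bounded gradient. A gauge change of $\Phi_1$ by $\tilde\chi-\chi$ makes $A_1-A_0$ bounded in $\mathbb D$ and changes nothing outside.

Now interpolate $u$ and $A$ linearly in the radial variable. Over the discs the energy density is bounded. Elsewhere we are interpolating $(\rho,Q)$ linearly, and the density is at most $C(e(\Phi_0)+e(\Phi_1))$.
\end{proof}

\begin{lemma}\label{lem:star}
Let $\Phi$ be a tame configuration on the trivial bundle over $S_r$, with energy at most $M$. Suppose that $Z\subset\bigcup_i\mathbb D_\ell(x_i)$, with degrees $d_i$ and $|x_i-x_j|\ge\eps r$ for $i\ne j$. There is $C$, depending only on $M,\eps,\lambda$ and the tame bounds, with the following property. If $1\le\ell\le r/C$ and $O\in B_{r/2}$, then $\Phi$ extends to $B_r$ with energy at most
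\[
\sum_i\sigma_{d_i}|x_i-O|+C\ell .
\]
\end{lemma}

\begin{proof}
Cover $Z$ by boundedly many discs of a large universal radius, and merge them until their doubles are disjoint. Call their centers $y_a$ and their degrees $n_a$. The radii and degrees are bounded, and we may assume that $\ell$ exceeds the radii. Put $r'=r-1-\ell$, and let $x_i'$ be the point where the segment $Ox_i$ meets $S_{r'}$. We define the extension in three regions.

\emph{The shell $B_{r-1}\setminus B_{r'}$.} For each $y_a$ near $x_i$, join $x_i'$ to $(1-1/r)y_a$ by a segment. It has length at most $C\ell$ and crosses the shell at an angle bounded below by a universal constant. Along it place a straight tube whose cross-section is a fixed smooth configuration of degree $n_a$, vacuum outside the unit disc. Extend each tube by the vacuum and take their product. The energy is at most $C\ell$. The slice on $S_{r'}$ is vacuum outside bounded discs about the $x_i'$, and has degrees $d_i$ in them.

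\emph{The region $B_{r'-1}\setminus B_L(O)$, with $L$ large and fixed.} Take disjoint cones of aperture $c\eps$ about the rays from $O$ through the $x_i$. In the $i$th cone place a straight vortex of degree $d_i$ along the ray. Multiply its $1-\rho$ and $Q$ by an angular cutoff that equals $1$ in the cone of half the aperture, and extend by the vacuum. By exponential decay, the energy in this region is at most $\sum\sigma_{d_i}|x_i-O|+C$. The slice on $S_{r'-1}$ is tame and has bounded energy.

\emph{The ball $B_L(O)$.} The slice on its boundary is tame and has total degree $\sum d_i=0$. In a suitable global gauge it has bounded $C^1$ norm, so a radial cutoff extends it with energy at most $C$.

Lemma \ref{lem:glue} fills the two remaining shells of width one.
\end{proof}

The matching lower bound has an error that is integrable in the radius.

\begin{lemma}\label{lem:lower}
Let $\Phi$ be a smooth configuration on $S_r$ with energy at most $M$. Suppose that $Z\subset\bigcup_i\mathbb D_L(x_i)$, $L\geq 1$, with degrees $d_i$ and $|x_i-x_j|\ge\eps r$ for $i\neq j$. If $r\ge r_0(M,L,\eps)$, then
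\[
E(\Phi,S_r)\ge\sum_i\sigma_{d_i}-Cr^{-3/2}.
\]
\end{lemma}

\begin{proof}
For $L\le t\le r^{1/4}$, let $g(t)$ be the energy outside $\bigcup_i\mathbb D_t(x_i)$. On these discs, normal coordinates distort the metric by a factor $1+O(r^{-3/2})$. Lemma \ref{lem:cut} therefore gives
\[
E(\Phi,S_r)\ge\sum_i\sigma_{d_i}-Cr^{-3/2}+g(t)+C_1g'(t)
\]
for some $C_1>0$. Average over $[L,r^{1/4}]$ with the weight $\exp(t/C_1)$. The weighted integral of $g+C_1g'$ is at least $-C_1M\exp(L/C_1)$, while the total weight exceeds any fixed power of $r$ for large $r$.
\end{proof}

\subsection{Sharp energy bounds}

For the rest of this section $\Phi$ is an entire minimizer satisfying (H2). It is tame by Lemma \ref{lem:reg}(1). Put $\cE(r)=E(\Phi,B_r)$, and let $\tau(r)$ be the energy of the slice on $S_r$. Then
\[
\cE'=\tau+\kappa,\qquad\kappa(r)=\frac12\int_{S_r}|D_\nu u|^2+|\iota_\nu F|^2 .
\]

\begin{proposition}\label{prop:sharp}
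There is $\Theta\in\Sigma$ such that $\cE(r)-\Theta r$ converges, $\tau(r)\to\Theta$ and $\kappa(r)\to0$ as $r\to\infty$. Moreover there are $L,\eps>0$ such that for every large $r$,
\begin{equation}\label{regular}
Z\cap S_r\subset\bigcup_i\mathbb D_L(x_i(r)),\qquad|x_i(r)-x_j(r)|\ge\eps r,\qquad\sum_i\sigma_{d_i(r)}=\Theta,
\end{equation}
where $i\ne j$ and the degrees $d_i(r)$ in the discs are nonzero.
\end{proposition}

\begin{proof}
Let $r_k\to\infty$ with $\tau(r_k)$ bounded, and pass to a subsequence as in Lemma \ref{lem:dec}. Minimality and Lemma \ref{lem:star}, with $O=0$ and $\ell=o(r_k)$, give
\begin{equation}\label{sandwich}
\limsup_k\frac{\cE(r_k)}{r_k}\le\sum_i\sigma_{d_i}\le\lim_k\tau(r_k).
\end{equation}

Take $b\notin\Sigma$ with $b>\liminf\cE(r)/r$. If $\cE(r)=br$ and $\cE'(r)\le b$ for arbitrarily large $r$, then \eqref{sandwich} gives $b\in\Sigma$. So for large $r$ the function $\cE(r)-br$ can vanish only with positive derivative. It therefore has eventually constant sign, which is negative by the choice of $b$. Hence $\cE(r)/r$ converges to some finite $\Theta$.

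If $\limsup\tau(r_k)\le\Theta$, then equality holds in \eqref{sandwich} and \eqref{chain}, and Corollary \ref{cor:eq} applies. Arguing by contradiction, we obtain $\delta,\eps,L>0$ such that \eqref{regular} holds, with nonzero degrees, for all large $r$ with $\tau(r)\le\Theta+\delta$. Such radii are unbounded, because $\liminf\cE'\le\Theta$. At these radii Lemmas \ref{lem:star} and \ref{lem:lower} give
\begin{equation}\label{two}
\cE(r)\le\Theta r+C,\qquad\tau(r)\ge\Theta-Cr^{-3/2}.
\end{equation}
The second inequality is trivially true at the other large radii. Integrating it and comparing with the first, we find
\[
\int_1^\infty\big(|\tau-\Theta|+\kappa\big)\,dr<\infty .
\]
In particular $\cE(r)-\Theta r$ converges.

By Lemma \ref{lem:reg}(2), $|\cE''(r)|\le C(\cE(r+1)-\cE(r-1))\le C$. So the integrable function $\cE'-\Theta$ tends to zero. Together with the lower bound in \eqref{two}, this gives $\tau\to\Theta$ and $\kappa\to0$. Hence \eqref{regular} holds at every large radius.
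\end{proof}

If $\Theta=0$, there are no discs. Gluing the slice to the vacuum by Lemma \ref{lem:glue} gives $\cE(r)\le C\tau(r)\to0$, so $\Phi$ is vacuum. From now on $\Theta>0$.

\subsection{Approximation by straight vortices}

Each disc in \eqref{regular} contains a zero of $u$. After adjusting $L$ and $\eps$, we take $x_i(r)$ to be such a zero. Since $\rho$ is Lipschitz, the radial projection of $x_i(r)$ onto $S_{r+h}$ lies in $Z$ for $|h|\le c$. So the discs at nearby radii correspond to each other bijectively. Their number $m$ is constant, and they can be labelled so that
\[
|x_i(r)-x_i(r')|\le C(1+|r-r'|).
\]
By homotopy invariance the degrees $d_i$ are constant. They add up to zero, so $m\ge2$. The last display also gives $\dist(x,Z)\ge c\min_i|x-x_i(|x|)|-C$ for large $|x|$. By Lemma \ref{lem:reg}(2),
\begin{equation}\label{decay}
e(x)\le C\exp\big(-c\min_i|x-x_i(|x|)|\big).
\end{equation}

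Fix $i$ and let $r_k\to\infty$. Along a subsequence, $x_i(r_k)/r_k\to\xi$, and $\Phi(\cdot+x_i(r_k))$ converges modulo gauge to a solution $\Psi$. Since $\kappa\to0$, the limit satisfies $D_\xi u=0$ and $\iota_\xi F=0$. In the gauge $A(\xi)=0$ it is thus the pull-back of its slice on $\xi^\perp$. That slice is a planar minimizer of degree $d_i$, by Corollary \ref{cor:eq}. So $\Psi$ is a straight vortex. Let $\beta\in\xi^\perp$ be the barycenter of its cross-section. It remains to control $\xi$ and the position of the axis.

The stress tensor
\[
\mathsf T_{jk}=e\,\delta_{jk}-\langle D_ju,D_ku\rangle-\sum_lF_{jl}F_{kl}
\]
is symmetric and divergence free, and $|\mathsf T|\le Ce$. Let $\tilde x_i(r)$ be the piecewise linear interpolation of $x_i(r)$ at integer radii. Put
\[
\zeta_i(x)=\phi\Big(\frac{|x-\tilde x_i(|x|)|}{\eps|x|}\Big),
\]
where $\phi$ is a smooth cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac13,\infty)$. The force and the torque of the $i$th end are
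\[
\mathbf f_i(r)=\int_{S_r}\zeta_i\,\mathsf T\nu,\qquad\mathbf t_i(r)=\int_{S_r}\zeta_i\,x\times\mathsf T\nu .
\]
By the divergence theorem their derivatives are $\int_{S_r}\mathsf T\nabla\zeta_i$ and $\int_{S_r}x\times\mathsf T\nabla\zeta_i$. These are $O(\exp(-cr))$ by \eqref{decay}. So $\mathbf f_i(r)$ and $\mathbf t_i(r)$ converge exponentially fast to vectors $\mathbf f_i$ and $\mathbf t_i$.

The straight vortex $\Psi$ satisfies $\mathsf T\xi=e\,\xi$. By \eqref{decay} and dominated convergence, $\mathbf f_i=\sigma_{d_i}\xi$. Hence $\xi=:\xi_i$ does not depend on the sequence, and $x_i(r)/r\to\xi_i$. The $\xi_i$ are distinct by \eqref{regular}.

Because $\mathbf f_i(r)$ converges exponentially fast,
\[
\mathbf t_i(r)=\sigma_{d_i}\,x_i(r)\times\xi_i+\int_{S_r}\zeta_i\,(x-x_i(r))\times\mathsf T\nu+o(1).
\]
The integral is bounded by \eqref{decay}, so $x_i(r)$ stays at bounded distance from the line $\R\xi_i$. Along our subsequence the integral tends to $\sigma_{d_i}\beta\times\xi_i$. Therefore
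\[
\sigma_{d_i}\,(x_i(r_k)+\beta)\times\xi_i\to\mathbf t_i .
\]
It follows that $\mathbf t_i=\sigma_{d_i}b_i\times\xi_i$ for a unique $b_i\perp\xi_i$, which does not depend on the sequence. Moreover, the component of $x_i(r_k)+\beta$ orthogonal to $\xi_i$ tends to $b_i$.

This proves assertion (3) of Theorem \ref{thm:ends}, and \eqref{decay} now gives (2). Assertion (1) is part of Proposition \ref{prop:sharp}. Finally, $\int_{S_r}\mathsf T\nu=0$ and $\int_{S_r}x\times\mathsf T\nu=0$, so $\sum\mathbf f_i=\sum\mathbf t_i=0$. This proves (4). \qed

\section{Proof of Theorem \ref{thm:junction}}\label{sec:junction}

Fix a cheapest splitting $n=p+q$, and put
\[
(d_1,d_2,d_3)=(p,q,-n),\qquad s_i=\sigma_{d_i},\qquad\Theta=s_1+s_2+s_3 .
\]
Among three nonzero integers, two have the same sign. Merging such pairs repeatedly shows that
\begin{equation}\label{split}
\sum_a\sigma_{n_a}\ge s_1+s_2\quad\text{whenever two or more nonzero integers $n_a$ add up to }\pm n .
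\end{equation}
By \eqref{strict}, the $s_i$ satisfy the strict triangle inequalities. So there are unit vectors $\xi_i$ with $\sum s_i\xi_i=0$. They are unique up to rotation and pairwise nonparallel. We call such a triple \emph{balanced}.

\subsection{The limiting network problem}

For an integral $1$-current $T$ with multiplicity $\theta$, let $\mu_T$ be the measure $\sigma_\theta\mathcal H^1$ on its carrier, and let $\M(T)$ be the total mass of $\mu_T$. For a $0$-current $\sum n_a\delta_{y_a}$ with distinct $y_a$, put $\M=\sum\sigma_{n_a}$. This is a network cost of Gilbert's type \cite{Gilbert}, and it is the mass of flat chains with coefficients in the normed group $(\mathbb Z,\sigma)$.

Besides the standard compactness and slicing theorems \cite{Federer}, we use two results on flat chains; see \cite{White1,White2}. First, $\M$ is lower semicontinuous under flat convergence. Second, a normal $1$-current is rectifiable if almost all of its slices by planes parallel to the coordinate planes are finite sums of point masses.

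\begin{lemma}\label{lem:network}
Let $(\xi_i)$ be balanced and $P_i=O+l_i\xi_i$ with $l_i>0$. Then $Y=\sum d_i\seg{O,P_i}$ is the unique minimizer of $\M$ among integral $1$-currents with boundary $\sum d_i\delta_{P_i}$.
\end{lemma}

\begin{proof}
A competitor can be prolonged along the third ray, so it suffices to treat $l_3$ as large as we like. The function $G(x)=\sum s_i|x-P_i|$ is strictly convex and $\nabla G(O)=0$. Thus $O$ is its only minimum point, and $G(O)=\M(Y)$. Projection onto the convex hull of the $P_i$ does not increase $\M$, so a minimizer exists. Let $T$ be any minimizer.

\emph{Step 1: monotonicity.} We attach exterior rays, as in \cite{EWW}. Fix $x\notin\{P_1,P_2,P_3\}$, let $T_r$ be the slice of $T$ by $\partial B_r(x)$, and put
\[
f(r)=\mu_T(B_r(x))+\sum_is_i(r-|P_i-x|)_+,\qquad g(r)=\M(T_r)+\sum_{|P_i-x|<r}s_i .
\]
For almost every $r$ we have $g(r)\in\Sigma$. Replacing the part of $T$ in $B_r(x)$ by the cone over its boundary gives $f(r)\le rg(r)$. The coarea formula gives $df\ge g\,dr$.

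Hence $f(r)/r$ is nondecreasing, and its limit at infinity is $\Theta$. If it is constant on $(0,r)$, then $df=g\,dr$ there. In that case $T$ is radial in $B_r(x)$, so its part in that ball is the cone over its boundary.

\emph{Step 2: local structure} (compare \cite{AA}). Let $\theta_0=\lim_{r\to0}f(r)/r$. We have $g\ge\theta_0$, and the mean of $g$ on $(0,r)$ tends to $\theta_0$. Since $\Sigma$ is locally finite, $g(r)=\theta_0$ for some small $r$ at which $f(r)\le rg(r)$. By Step 1, $T$ is a finite union of segments issuing from $x$ in $B_r(x)$. There cannot be just one segment. If there are two, they have the same multiplicity and, by minimality, are collinear. So away from the $P_i$, the current $T$ is a locally finite graph with straight edges, and at least three edges meet at each vertex.

\emph{Step 3: conclusion.} Consider the planes orthogonal to $\xi_3$ that separate $P_3$ from $P_1$ and $P_2$. Almost every such slice has total multiplicity $\pm n$. By \eqref{split}, it costs at least $s_1+s_2>s_3$ unless it is a single point. Since $\M(T)\le s_3l_3+s_1l_1+s_2l_2$, for large $l_3$ a set of these slices of positive measure consists of single points. So one of the planes is crossed by an edge $I$ of multiplicity $n$ that carries the whole flux.

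Suppose that both endpoints of $I$ are among the $P_i$, say $P_3$ and $P_1$. The rest of $T$ has boundary $d_2(\delta_{P_2}-\delta_{P_1})$, so by slicing it costs at least $s_2|P_2-P_1|$. Then $\M(T)\ge G(P_1)>G(O)$, which is impossible.

So some endpoint $x$ of $I$ is a vertex. At $x$, \eqref{split} gives $\theta_0\ge\Theta$. By Step 1, $f(r)/r$ is constant and $T=\sum d_i\seg{x,P_i}$, with $\M(T)=G(x)$. Therefore $x=O$ and $T=Y$.
\end{proof}

For a configuration $\Phi_k$ on $B_{r_k}$, define a measure and a $1$-current on $\overline B_1$ by
\[
\mu_k(U)=r_k^{-1}E(\Phi_k,r_kU),\qquad T_k(\alpha)=\frac1{2\pi}\int_{B_1}\tilde J_k\wedge\alpha ,
\]
where $\tilde J_k$ is the pull-back of the vorticity under $x\mapsto r_kx$. The next lemma uses the slicing method of \cite{JS}; for the self-dual energy see \cite{PPS}.

\begin{lemma}\label{lem:liminf}
Let $r_k\to\infty$ and $E(\Phi_k,B_{r_k})\le Cr_k$. Suppose that the boundary slices are tame, have bounded energy, and have limit data $(P_j,n_j)$. Then along a subsequence $\mu_k\to\mu$ and $T_k\to T$, where $T$ is an integral current, $\partial T=\sum n_j\delta_{P_j}$, and $\mu\ge\mu_T$.
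\end{lemma}

\begin{proof}
We begin with a statement on surfaces. Take configurations of bounded energy on planar domains or spheres, shrunk by the factor $1/r_k$. Suppose that their energy measures converge to $\eta$ and that $J/2\pi$ converges to $\omega$. If $\mathbb D$ is a disc with $\eta(\partial\mathbb D)=0$, there are circles converging to $\partial\mathbb D$ on which $\int e\to0$ before rescaling. On these circles $\rho\to1$ uniformly. By \eqref{J}, $\omega(\mathbb D)$ equals the enclosed degree for large $k$. So $\omega$ is a finite sum of point masses with integer weights. In the planar case, Lemma \ref{lem:cut} gives $\eta(\{y\})\ge\sigma_{\omega(\{y\})}$ at each of them.

By \eqref{J}, $T_k$ and $\partial T_k$ have bounded mass, so a subsequence converges in the flat norm to a normal current $T$. The statement above, applied to the boundary spheres, identifies $\partial T$.

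Extend $\Phi_k$ to $B_{2r_k}$ by pulling back its boundary slice along rays. This adds at most $Ct$ to $\mu_k(B_{1+t})$, and it adds $\sum n_j\seg{P_j,2P_j}$ to $T$. We may therefore argue in the open ball $B_2$.

Fix a unit vector $v$. Along a subsequence, the slices of $T_k$ by almost every plane orthogonal to $v$ converge to those of $T$. By Fatou's lemma, on almost every such plane the energy is bounded along a further subsequence. So almost every slice of $T$ is a finite sum of integer point masses, and $T$ is integral. Fatou's lemma and the coarea formula also give $\mu\ge|\vec T\cdot v|\,\mu_T$, where $\vec T$ is the unit tangent. Taking the supremum over a countable dense set of $v$ gives $\mu\ge\mu_T$.
\end{proof}

\subsection{Locating the junction}

Choose a small $\delta>0$ with the following property: if $|P_i-\xi_i|\le\delta$ for a balanced triple $(\xi_i)$, then the $P_i$ are distinct and the minimum point $O$ of $\sum s_i|x-P_i|$ lies in $B_{1/4}$. The directions from $O$ to the $P_i$ are then balanced.

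A ball $B_r(x)$ is \emph{good} for a configuration if its boundary slice satisfies two conditions:
\begin{enumerate}
\item it is tame and has energy at most $M_0$;
\item its set $Z$ lies in three discs $\mathbb D_{\sqrt r}(x+rP_i)$ of degrees $d_i$, where the $P_i$ are within $\delta$ of a balanced triple.
\end{enumerate}
For large $R$, let $\Psi_R$ be the configuration on $S_R$ obtained by placing fixed smooth vortices of degrees $d_i$ in the unit discs about the points $R\xi_i$, with vacuum elsewhere. We fix $M_0\ge\Theta+1$ and the tame bounds in (1) large enough to cover both $\Psi_R$ and the slices of solutions obeying Lemma \ref{lem:reg}(1).

\begin{lemma}\label{lem:iterate}
There is $r_0$ with the following property. If $\Phi$ minimizes the energy for its own boundary slice in a good ball $B_r(x)$ with $r\ge r_0$, then there is a good ball $B_{r'}(x')\subset B_{r/2}(x)$ with $r/8\le r'\le r/4$.
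\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\Phi_k$ on $B_{r_k}$ with $r_k\to\infty$. Along a subsequence, the boundary slices have limit data $(P_i,d_i)$, $i=1,2,3$. Let $O\in B_{1/4}$ be the corresponding minimum point, and $Y=\sum d_i\seg{O,P_i}$. Lemma \ref{lem:star} gives
\[
E(\Phi_k,B_{r_k})\le(\M(Y)+o(1))\,r_k .
\]
Lemmas \ref{lem:liminf} and \ref{lem:network} then force $T=Y$ and $\mu=\mu_Y$. By Lemma \ref{lem:reg}(1), $\Phi_k$ is tame on $\overline B_{r_k/2}$ with universal constants.

We have $\mu_k(B_{1/4}(O)\setminus B_{1/8}(O))\to\Theta/8$. So there are $t_k\in[\frac18,\frac14]$ such that the slices on $\partial B_{t_kr_k}(r_kO)$ have energy at most $\Theta+o(1)$. We may assume $t_k\to t$. Since $\mu(\partial B_t(O))=0$, the restrictions of $T_k$ to $B_{t_k}(O)$ converge to the restriction of $Y$ to $B_t(O)$.

By Lemma \ref{lem:liminf}, the limit data of these slices therefore consist of $((P_i-O)/|P_i-O|,\,d_i)$, $i=1,2,3$, and possibly some points of degree zero. Equality holds in \eqref{chain}, so Corollary \ref{cor:eq} shows that $Z$ meets the spheres only in three discs of bounded radius. Thus $B_{t_kr_k}(r_kO)$ is good for large $k$, a contradiction.
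\end{proof}

Let $\Phi_R$ minimize the energy in $B_R$ with boundary slice $\Psi_R$. It exists by the direct method in Coulomb gauge. The ball $B_R$ is good. Applying Lemma \ref{lem:iterate} repeatedly, we obtain nested good balls, the last of which has radius less than $r_0$. Translate its center to the origin.

By Lemma \ref{lem:star}, a good ball of large radius $r$ has energy at most $Cr$. By Lemma \ref{lem:reg}(1), the translated $\Phi_R$ are therefore tame on balls that exhaust $\R^3$ as $R\to\infty$. A subsequence converges in $C^\infty_{loc}$, modulo gauge, to an entire minimizer $\Phi$.

The good balls pass to the limit. So there are balls $B_r(x)$, with $|x|\le r/2$ and $r$ arbitrarily large, such that $E(\Phi,B_r(x))\le Cr$. On their boundaries $u$ vanishes only in three discs of radius $\sqrt r$, in which the degrees are $p,q,-n$. In particular (H2) holds, $\Phi$ is not vacuum, and Theorem \ref{thm:ends} applies. Each end crosses these spheres once, transversally, and contributes its degree there. The crossing points are at mutual distance at least $cr$. Hence $\Phi$ has exactly three ends, of degrees $p,q,-n$.

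By \eqref{balance}, the directions $\xi_i$ of the ends are balanced, and so span a plane. Let $h_i$ be the component of $b_i$ normal to this plane. The torque identity gives $\sum s_ih_i\xi_i=0$. Up to a factor, $\sum s_i\xi_i=0$ is the only linear relation among the $\xi_i$, so the $h_i$ are equal and the three axes are coplanar. Put the origin at the intersection of the first two axes. Then $b_3\times\xi_3=0$, so the third axis passes through it as well. Sliding $b_i$ along its axis does not affect Theorem \ref{thm:ends}, so we may take all $b_i=0$.

Finally, $\sigma_1\le\sigma_d$ for all $d\ne0$ by \eqref{strict}, so $2=1+1$ is a cheapest splitting. For it, $\sigma_1(\xi_1+\xi_2)=-\sigma_2\xi_3$, which gives the stated angle. \qed

\end{document}
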